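\documentclass[11pt]{amsart}
\title[Shadow complexity zero and Hilbert's tenth problem]
{Embeddings of 4-manifolds with shadow complexity zero and Hilbert's tenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assertion}{Assertion}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\fresh}{{\bullet}}

\begin{document}

\begin{abstract}
We study which 4-manifolds of shadow complexity zero, and which graph manifolds, embed in the 4-sphere.
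From a polynomial $f$ with integer coefficients we construct a shadow without true vertices.
Its 4-manifold $M$ embeds topologically in the 4-ball if and only if $f$ has a rational zero.
The boundary of $M$ is an irreducible graph manifold, and it has a locally flat embedding in $S^4$ under the same condition.
If $f$ has no rational zero, then $M$ embeds in no acyclic 4-manifold and $\partial M$ has no locally flat embedding in a homology 4-sphere.
Together with the recent negative solution of Hilbert's tenth problem over $\Q$, this shows that no algorithm decides whether a graph manifold has a locally flat embedding in $S^4$.
\end{abstract}

\maketitle

\section*{Introduction}

A {\itshape shadow} of a compact $4$-manifold, in the sense of Turaev \cite{Turaev}, is a locally flat simple polyhedron onto which the manifold collapses.
The least number of true vertices of a shadow is the {\itshape shadow complexity}, introduced by Costantino \cite{Costantino}.
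Manifolds of complexity zero have been classified in several settings.
Costantino and Thurston \cite{CT} showed that their boundaries are exactly the graph manifolds, which Waldhausen had classified \cite{Waldhausen}.
Martelli \cite{Martelli} determined the closed $4$-manifolds of complexity zero.
Naoe \cite{Naoe} proved that the only acyclic one is $D^4$, and Koda and Naoe \cite{KN} went on to acyclic manifolds with sphere boundary and complexity at most two.

After Naoe's theorem it is natural to ask which manifolds of complexity zero lie inside an acyclic $4$-manifold.
For their boundaries this is a case of the old problem of finding the closed $3$-manifolds that embed in $S^4$ \cite[Problem 3.20]{Kirby}.
Much of the work on that problem concerns graph manifolds: see Gilmer and Livingston \cite{GL} and Donald \cite{Donald} for sums of lens spaces, Crisp and Hillman \cite{CH} and Issa and McCoy \cite{IM} for Seifert manifolds, and Hillman's book \cite{Hillman} for locally flat embeddings in general.
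Embeddability in $S^3$ is decidable \cite{MSTW}.
Recognition of $S^4$ up to homeomorphism is not, by recent work of MacManus and Vankov \cite{MV}, whose proof rests on undecidable problems about fundamental groups.

In this paper we show that the topological embedding problem is undecidable already in complexity zero.
Its source here is arithmetic.

Let $Q$ be a finite system of equations of degree at most two with integer coefficients.
In Section 1 we construct from $Q$, by an algorithm, a compact connected oriented $4$-manifold $M_Q$.
It has shadow complexity zero, and $\partial M_Q$ is an irreducible graph manifold.
Our first theorem produces embeddings.

\begin{maintheorem}\label{thm:embed}
If $Q$ has a solution in integers, then $M_Q$ embeds topologically in $S^4$ with locally flat boundary.
\end{maintheorem}

The second theorem recovers a solution from an arbitrary embedding of the boundary.
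A {\itshape homology $4$-sphere} is a closed topological $4$-manifold with the integral homology of $S^4$.

\begin{maintheorem}\label{thm:obstruct}
If $\partial M_Q$ has a locally flat embedding in a homology $4$-sphere, then $Q$ has a solution in rational numbers.
\end{maintheorem}

An elementary choice of $Q$ closes the gap between the two theorems.

\begin{maincorollary}\label{cor:main}
There is an algorithm which assigns to each polynomial $f$ with integer coefficients a $4$-manifold $M$ of shadow complexity zero, bounded by an irreducible graph manifold, such that the following are equivalent.
\begin{enumerate}
\item $f$ has a rational zero.
\item $M$ embeds topologically in $D^4$.
\item $M$ embeds topologically in some compact acyclic $4$-manifold.
\item $\partial M$ has a locally flat embedding in $S^4$.
\item $\partial M$ has a locally flat embedding in some homology $4$-sphere.
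\end{enumerate}
\end{maincorollary}

Condition (1) is undecidable by the recent preprints of OpenAI \cite{OpenAI} and of Bhargava and Burungale \cite{BB}.
Hence each of the conditions (2)--(5) is undecidable.
These preprints are not used in the three statements above.

The proofs draw on several known ideas.
Infection by a knot with large signature is due to Cochran, Orr and Teichner \cite{COT2}, and Cha \cite{Cha1} used it to bound Betti numbers of fillings.
Cochran, Friedl and Teichner \cite{CFT} used Freedman's theory to undo infections along null-homotopic curves.
Hillman \cite{Hillman} studied the two sides of a hypersurface in $S^4$ through lower central series.
Hilbert's tenth problem was encoded in equations over nilpotent groups by Roman'kov \cite{Romankov}, and in embedding problems of high dimension by Manin and Weinberger \cite{MW}.

The difficulty particular to complexity zero is that two curves cannot cross on a shadow without creating a vertex.
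We can therefore multiply curves only up to conjugacy, and every multiplication introduces a conjugating element over which we have no control.
We use these conjugating elements as the unknowns.
The equations obtained in this way are homogeneous, and we exclude their trivial solution by a parity argument, which comes from triple lines with a M\"obius band as neighborhood.

The paper has four sections.
Section 1 recalls shadows and constructs $M_Q$.
Theorems \ref{thm:embed} and \ref{thm:obstruct} are proved in Sections 2 and 3, and Section 4 contains the applications.

Homology has integer coefficients unless others are indicated.
We write $a^b=b^{-1}ab$ and $[a,b]=a^{-1}a^b$.
The lower central series of a group $G$ is $\gamma_1G=G$, $\gamma_{k+1}G=[\gamma_kG,G]$, and we abbreviate $G/\gamma_kG$ to $G/\gamma_k$.

\section{Simple polyhedra and shadows}

\subsection{Shadows without true vertices}

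A compact polyhedron $X$ is {\itshape simple} if the link of each point is a circle, a theta graph, the complete graph $K_4$, an arc or a tripod.
Points with link $K_4$ are {\itshape true vertices}, and points with link an arc or a tripod form the boundary $\partial X$.
The components of the set where $X$ is a surface are its {\itshape regions}.

\begin{definition}
A simple polyhedron $X$ in a compact oriented smooth $4$-manifold $M$ is a {\itshape shadow} of $M$ if $X\cap\partial M=\partial X$, each point of $X$ has a neighborhood in $X$ lying in a smooth $3$-dimensional submanifold, and $M$ collapses onto $X$.
We say that $M$ has {\itshape shadow complexity zero} if it has a shadow without true vertices.
\end{definition}

We use the following standard facts; see \cite{Turaev,CT}.
An interior point $p$ of a region has a neighborhood $D^2\times D^2$ in $M$ which meets $X$ in $D^2\times\{0\}$ and $\partial M$ in $D^2\times\partial D^2$.
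We call $\{0\}\times\partial D^2$ the {\itshape fiber} over $p$.
Fibers over points of the same region are parallel.
To {\itshape make a hole} at $p$ is to remove this neighborhood and take the closure.
The rest of $X$ is a shadow of the resulting manifold.
The solid torus $\partial D^2\times D^2$, which now lies in the boundary, is the {\itshape wall} of the hole.
Thus the boundary changes by surgery on the fiber with its product framing.
Finally, if two $4$-manifolds are glued along tubular neighborhoods of boundary circles of their shadows, core to core, then the union of the shadows is a shadow of the result.

Regard $D^4$ as $\{(z,w)\in\C^2: |z|\le1,\ |w|\le1\}$.
For an integer $k$ set
\[
X_k=\Delta\cup\bigl\{\bigl(re^{i\theta},\pm(r-\tfrac12)e^{ik\theta/2}\bigr):\tfrac12\le r\le1,\ \theta\in\R\bigr\},
\qquad \Delta=\{|z|\le\tfrac12,\ w=0\}.
\]
This is an annulus or a M\"obius band with the disk $\Delta$ attached along its core.
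It is a shadow of $D^4$ without true vertices.
Its boundary $L_k$ is the $(2,k)$-torus link, and the fiber over $\Delta$ is the braid axis of $L_k$.

For $k\in\{0,1,7\}$ we define an operation $O_k$ on a manifold with a shadow.
Make one hole for each component of $L_k$.
Then glue in $D^4$ by identifying a tubular neighborhood of $L_k$ with the walls, so that orientations are compatible, cores go to cores, and the Seifert framing of each component goes to the product framing.
This creates no true vertex, and it creates one new region $\Delta$.

Let $J=L_7$.
To {\itshape infect} a $3$-manifold along a framed knot $\eta$ is to replace a tubular neighborhood of $\eta$ by the exterior of $J$, so that the longitude of $J$ goes to the meridian of $\eta$ and the meridian of $J$ goes to the framing curve.

\begin{lemma}\label{lem:operations}
Let $M$ and $\partial M$ be connected, and let $M'$ be the result of $O_k$.
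Let $u$, and for $k=0$ also $v$, be elements of $\pi_1(\partial M)$ freely homotopic to the fibers at the holes, with either orientation.
\begin{enumerate}
\item If $k=0$, then $M'$ is $M$ with a $1$-handle attached, and the fiber over $\Delta$ is a band sum of the two fibers along a band which passes once over this handle.
The gluing and a splitting $\pi_1(\partial M')=\pi_1(\partial M)*\langle g\rangle$ can be chosen so that this fiber represents $uv^g$.
\item If $k=1$, then $M'\cong M$, and the fiber over $\Delta$, suitably oriented, represents $u^2$.
\item If $k=7$, then $\partial M'$ is obtained from $\partial M$ by infection along the fiber.
\end{enumerate}
In (1) and (2), the fibers over the old regions are unchanged.
\end{lemma}

\begin{proof}
(1) Write the $w$-disk as two disks centered at $\pm\frac12$ joined by a band.
The products of the $z$-disk with the two disks fill the holes, and its product with the band is the $1$-handle.
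This gives the description of the fiber.
Each of the two fibers can enter the band sum with either orientation, because we may compose its gluing map with a reflection in both factors of $D^2\times D^2$.
Choose paths from the base point along which the fibers represent $u$ and $v$.
These paths and the band form a loop which passes once over the handle.
With a suitable orientation this loop is $g$.

(2) Since $L_1$ is an unknot, the operation refills the hole with $D^2\times D^2$.
The braid axis lies in $D^2\times\partial D^2$, where it has winding number two because it links $L_1$ twice.

(3) This is immediate from the definitions.
\end{proof}

We record the first two operations in terms of words.
Write
\[
u*v=uv^g,\qquad [u,\fresh]=u^{-1}*u=[u,g],
\]
where {\itshape each occurrence} of $*$ or $\fresh$ introduces a new letter $g$.
Repeated products are bracketed from the left, so that $u_1*u_2*\cdots*u_s=u_1u_2^{g_2}\cdots u_s^{g_s}$.
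By Lemma \ref{lem:operations}, any word formed from fibers by inversion, squaring and $*$ can be {\itshape built}: after some operations $O_0$ and $O_1$ there is a region whose fiber represents it.
A word which has been built can be used again any number of times, with the same letters, by making further holes in its region.
Words to which we give a name are built only once.

\subsection{The manifold $M_Q$}

Let $x_1,\dots,x_n$ be the unknowns of $Q$, and put $x_0=1$.
Write each equation in the form $\sum_{i,j=0}^n q_{ij}x_ix_j=0$.
Let $R$ be the lattice of symmetric integer matrices $(m_{ij})_{0\le i,j\le n}$ such that $\sum q_{ij}m_{ij}=0$ for every equation.
Choose a basis $r^1,\dots,r^s$ of $R$, which may be empty.
Set
\[
m=(n+1)^2+1,\qquad N=2m-1 .
\]

Given $m$ symbols $t$ and $a_{ij}$ ($0\le i,j\le n$), we name the words
\[
c_{ij}=[a_{ij},\fresh],\qquad b_j=c_{0j}*\cdots*c_{nj},\qquad d_j=[b_j,\fresh].
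\]
For $1\le l\le s$, let $\alpha_l$ be a $*$-product in which each $a_{ij}$ occurs $|r^l_{ij}|$ times, with exponent the sign of $r^l_{ij}$.
For a word $u$, put
\[
P(u)=u^{-2}*(u*t^{-1})^2*t^2 .
\]
The {\itshape test words} of $(t,a_{ij})$ are
\begin{gather}
[a_{i0}*\cdots*a_{in},\fresh]^{-1}*c_{i0}*\cdots*c_{in}\qquad(0\le i\le n),\tag{T1}\\
d_0*\cdots*d_n*[[\alpha_1,\fresh],\fresh]^{-1}*\cdots*[[\alpha_s,\fresh],\fresh]^{-1},\tag{T2}\\
P(a_{00})*c_{00}^{-1},\qquad P(b_0)*d_0^{-1}.\tag{T3}
\end{gather}

The construction has four steps.

\smallskip
\noindent{\itshape Step 0.}
Take $N$ copies of $S^2\times D^2$, with the zero sections $S_1,\dots,S_N$ as shadows.
Join consecutive copies by $O_0$.
We obtain the boundary connected sum $M_0=\natural^N(S^2\times D^2)$.
The fibers over the $S_i$ give a free basis $v_1,\dots,v_N$ of $\pi_1(\partial M_0)$.
Let $y_1,\dots,y_{N-1}$ be the fibers over the new regions.

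\smallskip
\noindent{\itshape Step 1.}
For each $(i,j,k,l)\in\{1,\dots,N\}^4$, build a separate word
$[[[v_i,\fresh],\fresh],\fresh]$.
Then make one hole in the region of each of these $N^4$ words, and leave it unfilled.
Call the result $M_1$.
From now on $v_i$ and $y_i$ denote elements of $\pi_1(\partial M_1)$ freely homotopic to the same fibers as before.

\smallskip
\noindent{\itshape Step 2.}
For each $m$-element subset of $\{v_1,\dots,v_N\}$, label its elements as $t$ and $a_{ij}$ in some way, and build the test words.
Different subsets use different letters.
Also build the words $[y_i,\fresh]$ and count them among the test words; they serve only to make the boundary irreducible.
Call the result $M_2$, and set $Y_0=\partial M_2$.

\smallskip
\noindent{\itshape Step 3.}
Triangulate $Y_0$, say with $T$ tetrahedra, and put
\begin{equation}\label{eq:ell}
\ell=363090\,T+2\operatorname{rank}H_1(Y_0).
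\end{equation}
Apply $O_7$ at $\ell$ points in the region of each test word.
The result is $M_Q$, and we set $Y=\partial M_Q$.

\smallskip
All gluings are explicit, so the shadow and triangulations of $M_Q$ and $Y$ can be computed from $Q$.
By construction $M_Q$ has shadow complexity zero.

The manifold $Y$ is obtained from $Y_0$ by infections along fibers.
Hence $H_*(Y)\cong H_*(Y_0)$.
By van Kampen's theorem there is an epimorphism
\[
p\colon\pi_1(Y)\to\pi_1(Y_0)
\]
whose kernel is normally generated by the commutator subgroups of the inserted knot groups.
A knot group has cyclic image in any nilpotent group.
Therefore every homomorphism from $\pi_1(Y)$ to a nilpotent group factors through $p$.

\begin{lemma}\label{lem:graph}
$Y$ is an irreducible graph manifold.
\end{lemma}

\begin{proof}
We list pieces which decompose $Y$ along tori.
Each operation $O_7$ contributes the exterior of $J$.
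For each unfilled hole in Step 1, the operation $O_0$ which created its region contributes the exterior of $L_0$, surgered along the braid axis with framing zero.
This is $T^2\times[0,1]$.

Every other operation $O_0$ or $O_1$ contributes the exterior of the union of $L_k$ and its axis, which is the product of a pair of pants with $S^1$ or a cable space.
It also contributes the product of $S^1$ with the disk $\Delta$ minus its holes, and this disk has at least one hole.
Each sphere $S_i$ contributes the product of $S^1$ with a sphere with at least two holes.

All these pieces are irreducible Seifert manifolds with incompressible boundary.
The lemma follows.
\end{proof}

\begin{lemma}\label{lem:free}
There are a finitely generated free group $F$ and a homomorphism $F\to\pi_1(Y_0)$ which induces an isomorphism $F/\gamma_4\cong\pi_1(Y_0)/\gamma_4$.
The classes of $v_1,\dots,v_N$ are part of a basis of $H_1(Y_0)$.
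\end{lemma}

\begin{proof}
The manifold $\partial M_0$ is the $0$-surgery on an unlink $U_1\cup\dots\cup U_N$.
The fibers over $S_i$ are $0$-framed meridians of $U_i$.

Let $u$ be a $0$-framed fiber in such a diagram.
To build $[u,\fresh]$ we take two oppositely oriented parallel copies of $u$ and join them by a band over a new $1$-handle.
In the diagram this is a short band encircled by a new $0$-framed unknot.
The band sum and this unknot form the untwisted Bing double of $u$, and the band sum is again $0$-framed.
Thus each word of Step 1 contributes four components.
They are obtained from a meridian of some $U_i$ by Bing doubling it, then doubling one of the two new components, and then doing so once more.
Making the hole is $0$-surgery on the last fiber.
Step 2 only attaches $1$-handles, and each of them adds a split unknot to the diagram.
Hence $Y_0$ is the $0$-surgery on a link $L$ which contains the $U_i$.

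Every sublink of $L$ with at most four components is trivial.
Indeed, if it consists of the four components of one word, then it is an iterated Bing double of an unknot.
Otherwise it omits at least one of the four components of each word, and the remaining ones form an unlink in a ball split from the rest.

It follows that all Milnor invariants of $L$ of length at most four vanish.
By Milnor's theorem \cite{Milnor}, the meridians of $L$ freely generate $\pi_1(S^3\setminus L)/\gamma_4$ as a nilpotent group of class three, and the longitudes are trivial in this quotient.
So the quotient is unchanged by $0$-surgery.
\end{proof}

\section{Proof of Theorem \ref{thm:embed}}

We first embed $M_2$ smoothly so that the test words die in its complement.
We then use topological surgery to account for Step 3.

\begin{lemma}\label{lem:solve}
Suppose that $Q$ has an integer solution.
Let $\Gamma$ be a nilpotent group of class at most three, and let $t,a_{ij}$ be any elements of $\Gamma$.
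Then the letters in {\rm(T1)--(T3)} can be given values in $\Gamma$ for which all these words are trivial.
\end{lemma}

\begin{proof}
Let $(\xi_1,\dots,\xi_n)$ be the solution and put $\xi_0=1$.
The matrix $(\xi_i\xi_j)$ lies in $R$, so it equals $\sum_l\lambda_lr^l$ with $\lambda_l\in\Z$.
Choose the letters in the named words so that
\[
c_{ij}=[a_{ij},t^{\xi_i}],\qquad b_j=c_{0j}\cdots c_{nj},\qquad d_j=[b_j,t^{\xi_j}].
\]

The identity $[xy,h]=[x,h]^y[y,h]$ shows that $[a_{i0}\cdots a_{in},t^{\xi_i}]$ is a product of conjugates of $c_{i0},\dots,c_{in}$, in this order.
So (T1) can be made trivial.

In $\Gamma$, the triple commutator $[[x,y],z]$ is central and multiplicative in each variable.
With $z_{ij}=[[a_{ij},t],t]$ we therefore have
\[
d_0\cdots d_n=\prod_{i,j}z_{ij}^{\xi_i\xi_j}=\prod_l\,[[\alpha_l,t^{\lambda_l}],t].
\]
So (T2) can be made trivial.

If the letters introduced by $P$ are set equal to $1$, then
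\[
P(u)=u^{-2}(ut^{-1})^2t^2=[u,t].
\]
Since $c_{00}=[a_{00},t]$ and $d_0=[b_0,t]$, the words (T3) can be made trivial as well.
\end{proof}

\begin{lemma}\label{lem:smooth}
Suppose that $Q$ has an integer solution.
Then $M_2$ has a smooth embedding in $S^4$ whose closed complement $B$ satisfies the following: $\pi_1(B)$ is nilpotent, the map $\pi_1(Y_0)\to\pi_1(B)$ is onto, and every test word is trivial in $\pi_1(B)$.
\end{lemma}

\begin{proof}
Embed $M_0$ in the standard way, with closed complement $B=\natural^N(S^1\times D^3)$.
Then $\pi_1(B)$ is the free group on $v_1,\dots,v_N$.
We follow the construction inside $S^4$, and keep writing $B$ for the closed complement.

The operation $O_1$ does not change the manifold.
For $O_0$, we embed the $1$-handle as a neighborhood of a properly embedded arc in $B$.
By general position this does not change $\pi_1(B)$ or the images of the elements already present.
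The arc may be taken in any homotopy class relative to its endpoints.
Hence we can prescribe the image of the new letter in $\pi_1(B)$ arbitrarily.
Making an unfilled hole attaches a $2$-handle to $B$ along the fiber.

In Step 1, give the three letters of the word indexed by $(i,j,k,l)$ the values $v_j,v_k,v_l$.
The holes then kill the commutators $[[[v_i,v_j],v_k],v_l]$, which normally generate the fourth term of the lower central series.
So $\pi_1(B)$ becomes nilpotent of class three.
Its abelianization is generated by the fibers over the $S_i$.
A subgroup of a nilpotent group which maps onto the abelianization is the whole group, so $\pi_1(\partial M_1)\to\pi_1(B)$ is onto.

In Step 2, give the letters the values provided by Lemma \ref{lem:solve}, and give the letters in $[y_i,\fresh]$ the value $1$.
\end{proof}

We use the following case of Freedman's sphere embedding theorem; see \cite[Theorem 5.1B]{FQ}, and \cite{PRT} for the assertion on dual spheres.
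Here $\lambda$ and $\mu$ are the intersection and self-intersection numbers over the group ring of the fundamental group.

\begin{proposition}[Freedman]\label{prop:freedman}
Let $V$ be a compact connected oriented topological $4$-manifold with nilpotent fundamental group.
Let $e_1,\dots,e_r,f_1,\dots,f_r$ be framed immersed spheres in $V$ with $\mu(e_i)=0$, $\lambda(e_i,e_j)=0$ and $\lambda(e_i,f_j)=\delta_{ij}$.
Then the $e_i$ are regularly homotopic to disjoint locally flat embedded spheres which have geometrically dual immersed spheres.
\end{proposition}

Surgery on these embedded spheres lowers the Euler characteristic by $2r$.
Because of the dual spheres, it does not change the fundamental group.

Let $S^3_0(J)$ be the $0$-surgery on $J$.
The next lemma is standard; compare \cite{CFT}.

\begin{lemma}\label{lem:W}
$S^3_0(J)$ bounds a compact oriented topological $4$-manifold $W$ such that $\pi_1(W)\cong\Z$ is generated by the meridian of $J$ and the intersection form of $W$ is a sum of hyperbolic planes.
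Moreover $\chi(W)=\operatorname{rank}H_2(W)$.
\end{lemma}

\begin{proof}
The knot $J$ has determinant $7$, so its Arf invariant is zero.
This invariant detects the class of $S^3_0(J)$ in $\Omega_3^{\rm spin}(S^1)\cong\Z/2$.
Hence $S^3_0(J)$ bounds a spin manifold over $S^1$, and surgeries on circles make its fundamental group $\Z$.
The inclusion of the boundary is an isomorphism on $H_1$.
By duality, the third homology vanishes and the intersection form is unimodular.
The form is even, so its signature is divisible by $8$.
Connected sums with copies of Freedman's $\pm E_8$-manifolds \cite{Freedman} make the signature zero, and then the form is hyperbolic.
\end{proof}

For each fiber $\eta$ used in Step 3, glue a copy of $W$ to $Y_0\times[0,1]$, identifying the surgery solid torus in $S^3_0(J)$ with the framed neighborhood of $\eta\times\{1\}$.
We obtain a cobordism $Z$ from $Y_0$ to $Y$.
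The inclusion of each gluing solid torus into $W$ is an isomorphism on $\pi_1$.
Hence $\pi_1(Z)=\pi_1(Y_0)$, and the inclusion of $Y$ induces $p$.

\begin{proof}[Proof of Theorem \ref{thm:embed}]
Take $B$ as in Lemma \ref{lem:smooth}, and set $V=B\cup_{Y_0}Z$.
Then $\partial V=Y$ and $\pi_1(V)=\pi_1(B)$.
Each $\eta$ represents a test word, so each copy of $\pi_1(W)$ maps trivially to $\pi_1(V)$.

Since $H_2(\Z)=0$, a hyperbolic basis of $H_2(W)$ is represented by immersed spheres in $W$.
Add local double points so that the signed number of double points of each sphere is zero.
The spheres are then framed.
Their intersection and self-intersection numbers over $\Z[\pi_1(V)]$ equal the integer ones, since all loops in $W$ are null-homotopic in $V$.
We apply Proposition \ref{prop:freedman} to these bases in all copies of $W$ and perform the surgeries.
The result is a topological $4$-manifold $B'$ with
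\[
\partial B'=Y,\qquad \pi_1(B')=\pi_1(B),\qquad \chi(B')=\chi(B).
\]

The operation $O_7$ removes a $4$-ball and glues in another $4$-ball along the same solid torus.
Hence $\pi_1(M_Q)=\pi_1(M_2)$ and $\chi(M_Q)=\chi(M_2)$.
The inserted knot groups die both in $M_Q$ and in $B'$.
So the maps from $\pi_1(Y)$ to $\pi_1(M_Q)$ and $\pi_1(B')$ factor through $p$.
The induced maps on $\pi_1(Y_0)$ are those given by the inclusions into $M_2$ and $B$, because they agree with them on loops which avoid the fibers $\eta$.
As $p$ is onto, van Kampen's theorem gives
\[
\pi_1(M_Q\cup_YB')\cong\pi_1(M_2\cup_{Y_0}B)=1 .
\]
Also $\chi(M_Q\cup_YB')=2$.
Thus $M_Q\cup_YB'$ is a homotopy $4$-sphere, and it is homeomorphic to $S^4$ by \cite{Freedman}.
\end{proof}

\section{Proof of Theorem \ref{thm:obstruct}}

In this section we show that both sides of any embedding of $Y$ kill the test words in torsion-free nilpotent quotients.
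We then read a solution of $Q$ from one such quotient.

\subsection{Basic lemmas on signatures}

For a closed oriented $3$-manifold $E$ and a homomorphism $\varphi\colon\pi_1(E)\to G$, let $\rho(E,\varphi)$ be the Cheeger--Gromov invariant \cite{CG}.
If $E$ bounds a compact oriented topological $4$-manifold over $G$, then $\rho(E,\varphi)$ is the $L^2$-signature of that manifold minus its ordinary signature.
It is unchanged when $G$ is replaced by a group containing it; see \cite{COT1,Cha1}.
We need two estimates.

\begin{proposition}[Cha]\label{prop:cha}
\leavevmode
\begin{enumerate}
\item If $E$ has a triangulation with $T$ tetrahedra, then $|\rho(E,\varphi)|\le363090\,T$ for every $\varphi$ \cite{Cha2}.
\item If $G$ is finitely generated, torsion-free and nilpotent, and $\varphi$ extends over a compact connected oriented topological $4$-manifold $C$ with boundary $E$, then $|\rho(E,\varphi)|\le2\operatorname{rank}H_2(C)$ \cite[Theorem 1.1]{Cha1}.
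\end{enumerate}
\end{proposition}

The next lemma is the infection formula of \cite[Proposition 3.2]{COT2} in our setting.

\begin{lemma}\label{lem:rho}
Let $\varphi\colon\pi_1(Y_0)\to G$ be a homomorphism to a torsion-free group.
Suppose that exactly $\nu$ of the fibers used in Step 3 have nontrivial image.
Then
\[
|\rho(Y,\varphi\circ p)-\rho(Y_0,\varphi)|=\tfrac{24}{7}\,\nu .
\]
\end{lemma}

\begin{proof}
The difference is, up to sign, the signature defect of the cobordism $Z$.
With any local coefficients, a gluing solid torus has no second homology, and its first homology injects into that of $W$.
By the Mayer--Vietoris sequence, the intersection form of $Z$ is the orthogonal sum of a zero form and the forms of the copies of $W$.
In particular $Z$ has signature zero.

A copy of $W$ whose fiber has trivial image has $L^2$-signature zero.
For every other copy, $\pi_1(W)=\Z$ injects into $G$.
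Its $L^2$-signature is then the average of the Levine--Tristram signature of $J$ over the unit circle \cite[Proposition 5.1]{COT2}, up to a sign which is the same for all copies.
On the upper half circle, this signature function starts at zero and has three equal jumps of size $2$, at the angles $\pi/7$, $3\pi/7$ and $5\pi/7$.
Its average has absolute value $2(6+4+2)/7=24/7$.
\end{proof}

\subsection{The two sides of an embedding}

Assume from now on that $Y$ is a locally flat submanifold of a homology $4$-sphere.
It separates the ambient manifold into two compact topological $4$-manifolds $C_1$ and $C_2$, which we call the {\itshape sides}.
The Mayer--Vietoris sequence gives
\begin{equation}\label{eq:split}
H_q(Y)\cong H_q(C_1)\oplus H_q(C_2)\qquad(q=1,2),
\end{equation}
and the same holds with coefficients in $\Z/2$.
By Lemma \ref{lem:free}, the groups $H_1(C_i)$ are free abelian.
A homomorphism from $\pi_1(C_i)$ to a nilpotent group restricts to $\pi_1(Y)$ and then factors through $p$.
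In this way it determines a homomorphism on $\pi_1(Y_0)$.

\begin{assertion}\label{as:kill}
Let $C$ be a side and let $G$ be a finitely generated torsion-free nilpotent group.
Every homomorphism $\varphi\colon\pi_1(Y_0)\to G$ determined by a homomorphism $\pi_1(C)\to G$ kills all the test words.
\end{assertion}

\begin{proof}
By \eqref{eq:split}, the rank of $H_2(C)$ is at most that of $H_1(Y_0)$.
Proposition \ref{prop:cha} and \eqref{eq:ell} give
\[
|\rho(Y,\varphi\circ p)|+|\rho(Y_0,\varphi)|\le\ell .
\]
If a test word survived, then $\nu\ge\ell>0$ in Lemma \ref{lem:rho}, which is a contradiction.
\end{proof}

\begin{assertion}\label{as:lift}
Let $C$ be a side and let $G$ be a nilpotent group of class at most three.
Every homomorphism $H_1(C)\to G/\gamma_2$ is induced by a homomorphism $\pi_1(C)\to G$.
\end{assertion}

\begin{proof}
We follow Stallings \cite{Stallings} and Dwyer \cite{Dwyer}.
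Put $\pi=\pi_1(Y)$ and $\Pi=\pi_1(C)$, and let $k\in\{2,3\}$.
By Lemma \ref{lem:free} and the properties of $p$, we have $\pi/\gamma_4\cong F/\gamma_4$.
So $H_2(Y)\to H_2(\pi/\gamma_k)$ factors through
$H_2(F/\gamma_{k+1})\to H_2(F/\gamma_k)$, and this map is zero by Hopf's formula.
The map $H_2(Y)\to H_2(\Pi)$ is onto by \eqref{eq:split}.
Therefore $H_2(\Pi)\to H_2(\Pi/\gamma_k)$ is zero.
The exact sequence
\[
H_2(\Pi)\to H_2(\Pi/\gamma_k)\to\gamma_k\Pi/\gamma_{k+1}\Pi\to0
\]
now gives a natural isomorphism $H_2(\Pi/\gamma_k)\cong\gamma_k\Pi/\gamma_{k+1}\Pi$.
The same isomorphism holds for free groups.

Choose a free group $F'$ and a homomorphism $F'\to\Pi$ which is an isomorphism on $H_1$.
Applying the five lemma for $k=2$ and then for $k=3$, we obtain $F'/\gamma_4\cong\Pi/\gamma_4$.
The assertion follows from the universal property of $F'/\gamma_4$.
\end{proof}

We do not know how the classes $v_i$ are distributed between the two sides.
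This is the reason for using all subsets in Step 2.

\begin{assertion}\label{as:subset}
There are a side $C$ and $m$ of the elements $v_1,\dots,v_N$ whose images in $H_1(C;\Z/2)$ are linearly independent.
\end{assertion}

\begin{proof}
By Lemma \ref{lem:free}, the $v_i$ span a subspace of dimension $2m-1$ in $H_1(Y;\Z/2)$.
By \eqref{eq:split}, its image in one of the two sides has dimension at least $m$.
\end{proof}

\subsection{Recovering a solution}

Fix a side $C$ and a subset as in Assertion \ref{as:subset}.
Denote the elements of the subset by $t$ and $a_{ij}$, as in Step 2.

Let $A$ be the free module over $\Z[\ep]/(\ep^3)$ with basis $e_{ij}$ ($0\le i,j\le n$).
Let $G=A\rtimes\Z$, and write $\deg\colon G\to\Z$ for the projection.
The action is defined by
\[
u^g=(1+\ep)^{\deg g}u\qquad(u\in A,\ g\in G).
\]
We write $A$ additively.
Then $\gamma_2G=\ep A$, $\gamma_3G=\ep^2A$ and $\gamma_4G=1$.
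So $G$ is finitely generated, torsion-free and nilpotent of class three, and $G/\gamma_2=(A/\ep A)\oplus\Z\cong\Z^m$.
For $u,v\in\ep^rA$ and $g\in G$ we have
\begin{equation}\label{eq:leading}
uv^g\equiv u+v\pmod{\ep^{r+1}A},\qquad [u,g]\equiv(\deg g)\,\ep u\pmod{\ep^{r+2}A}.
\end{equation}

The matrix of the classes of $t$ and $a_{ij}$ in a basis of $H_1(C)$ has an $m\times m$ minor with odd determinant $\delta$.
By Cramer's rule, some homomorphism $H_1(C)\to\Z^m$ sends these classes to $\delta$ times the standard basis.
Assertions \ref{as:lift} and \ref{as:kill} then give a homomorphism $\pi_1(Y_0)\to G$ which kills all the test words and for which
\[
a_{ij}\in\delta e_{ij}+\ep A,\qquad \deg t=\delta .
\]
Here and below we denote words and letters by the same symbols as their images in $G$.
Let $\xi_{ij}$ be the degree of the letter in $c_{ij}=[a_{ij},\fresh]$, and let $\kappa_j$ be the degree of the last letter in $d_j=[b_j,\fresh]$.

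\begin{assertion}\label{as:matrix}
The number $\xi_{ij}$ does not depend on $j$.
If we denote it by $\xi_i$, then the matrix $(\xi_i\kappa_j)$ belongs to $R$.
\end{assertion}

\begin{proof}
Let $\xi_i$ be the degree of the letter $\fresh$ displayed in (T1).
By \eqref{eq:leading}, the triviality of (T1) gives
\[
\sum_j(\xi_{ij}-\xi_i)\,\delta\ep e_{ij}\equiv0\pmod{\ep^2A}.
\]
Hence $\xi_{ij}=\xi_i$.
It follows that
\begin{equation}\label{eq:bd}
b_j\equiv\delta\ep\sum_i\xi_ie_{ij}\pmod{\ep^2A},\qquad d_j=\delta\ep^2\sum_i\xi_i\kappa_je_{ij}.
\end{equation}
In the same way, $[[\alpha_l,\fresh],\fresh]=\lambda_l\delta\ep^2\sum_{i,j}r^l_{ij}e_{ij}$, where $\lambda_l$ is the product of the degrees of the two letters.
The triviality of (T2) now says that $(\xi_i\kappa_j)=\sum_l\lambda_lr^l$.
\end{proof}

So far the matrix could be zero.
The words (T3) rule this out.

\begin{assertion}\label{as:parity}
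Let $r\in\{0,1\}$, and let $u$ be an element of $\ep^rA$ whose class in $\ep^rA/\ep^{r+1}A$ is not divisible by $2$.
Suppose that, for some values of its letters in $G$, the element $P(u)$ is conjugate to $[u,h]$.
Then $\deg h$ is odd.
\end{assertion}

\begin{proof}
By definition,
\[
P(u)=u^{-2}\,(u't_1^{-1})^2\,t_2^2,
\]
where $u'=(1+\ep)^ku$ for some integer $k$, and $t_1,t_2$ are conjugates of $t$.
Write $t_2=t_1w$ with $w\in\gamma_2G=\ep A$.
Then
\[
(u't_1^{-1})^2=u'\,(u')^{t_1}\,t_1^{-2},\qquad t_2^2=t_1^2\,w^{t_1}w .
\]
Hence, with $\theta=1+(1+\ep)^\delta$,
\[
P(u)=(\theta u'-2u)+\theta w,\qquad \theta u'-2u\equiv(\delta+2k)\,\ep u\pmod{\ep^{r+2}A}.
\]
By hypothesis $P(u)\in\ep^{r+1}A$, so $\theta w\in\ep^{r+1}A$.
The constant term of $\theta$ is $2$, so multiplication by $\theta$ is injective on $A/\ep^{r+1}A$.
Therefore $w\in\ep^{r+1}A$.
Comparing with \eqref{eq:leading}, we obtain
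\[
(\deg h)\,\ep u\equiv(\delta+2k)\,\ep u+2w\pmod{\ep^{r+2}A}.
\]
The class of $\ep u$ in the free abelian group $\ep^{r+1}A/\ep^{r+2}A$ is not divisible by $2$.
Thus $\deg h\equiv\delta\equiv1\pmod2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstruct}]
The first word in (T3) is trivial, so $P(a_{00})$ is conjugate to $c_{00}$.
Assertion \ref{as:parity}, with $r=0$, shows that $\xi_0$ is odd.
By \eqref{eq:bd}, the coefficient of $\ep e_{00}$ in $b_0$ is then odd.
The second word in (T3) and Assertion \ref{as:parity}, with $r=1$, show that $\kappa_0$ is odd.

By Assertion \ref{as:matrix}, the matrix $(\xi_i\kappa_j)$ lies in $R$.
In particular it is symmetric, so $\kappa_j=\kappa_0\xi_j/\xi_0$.
Put $x_i=\xi_i/\xi_0$.
Then $x_0=1$ and
\[
\xi_i\kappa_j=\xi_0\kappa_0\,x_ix_j,\qquad \xi_0\kappa_0\ne0 .
\]
By the definition of $R$, the rational numbers $x_1,\dots,x_n$ satisfy every equation of $Q$.
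\end{proof}

\section{Applications}

We begin with the choice of $Q$ mentioned in the introduction.

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $f$ have $k$ variables and degree at most $d$.
Consider the integer polynomial
\[
\tilde f(u_1,\dots,u_k,w_1,\dots,w_4)=v^df(u_1/v,\dots,u_k/v),\qquad v=1+w_1^2+\dots+w_4^2 .
\]
A rational zero of $\tilde f$ gives a rational zero of $f$, since $v\ge1$.
Conversely, a rational zero of $f$ has a positive common denominator, and so it gives an integer zero of $\tilde f$ by Lagrange's four-square theorem.
Introduce a new unknown for each product needed to evaluate $\tilde f$.
This turns $\tilde f=0$ into a system $Q$ of degree at most two.
It has an integer solution if $f$ has a rational zero, and it has no rational solution otherwise.
Let $M=M_Q$.
Its boundary is an irreducible graph manifold by Lemma \ref{lem:graph}.

Theorem \ref{thm:embed} shows that (1) implies (4).
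It also shows that (1) implies (2), after we remove a small open ball from the complement of $M$.
Clearly (2) implies (3), and (4) implies (5).
Suppose that (3) holds.
The double of a compact acyclic $4$-manifold is a homology $4$-sphere.
By invariance of domain, the interior of $M$ is open in this double, so a parallel copy of $\partial M$ in a collar is locally flat.
Thus (5) holds.
Finally, (5) implies (1) by Theorem \ref{thm:obstruct}.
\end{proof}

We now invoke the negative solution of Hilbert's tenth problem over $\Q$.

\begin{theorem}[OpenAI \cite{OpenAI}; Bhargava and Burungale \cite{BB}]\label{thm:H10}
No algorithm decides whether a given polynomial with integer coefficients has a rational zero.
\end{theorem}

\begin{corollary}
\leavevmode
\begin{enumerate}
\item No algorithm decides whether a closed irreducible graph manifold has a locally flat embedding in $S^4$, or whether it has one in some homology $4$-sphere.
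\item No algorithm decides whether a $4$-manifold given by a shadow without true vertices embeds topologically in $D^4$, or whether it embeds in some compact acyclic $4$-manifold.
\item In each of these problems, the set of manifolds which do not embed is not recursively enumerable.
\end{enumerate}
\end{corollary}

\begin{proof}
Parts (1) and (2) follow from Corollary \ref{cor:main} and Theorem \ref{thm:H10}.
The polynomials which have a rational zero form a recursively enumerable set.
By Theorem \ref{thm:H10} its complement is not recursively enumerable, and (3) follows.
\end{proof}

By part (3), any effectively given sequence of computable obstructions to locally flat embedding in $S^4$ fails to detect some graph manifold which does not embed.

\begin{remark}
The obstruction in Theorem \ref{thm:obstruct} applies in particular to smooth embeddings.
The embeddings of Theorem \ref{thm:embed} come from Proposition \ref{prop:freedman}, and we do not know whether they can be made smooth.
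Our method therefore does not settle the smooth embedding problem for graph manifolds.
\end{remark}

\end{document}
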